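\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The numbers of plane curves are not P-recursive]
{The numbers of long plane curves and of Gauss words are not P-recursive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a_n$ be the number of topological types of long plane curves with $n$ crossings. We prove that $\sum_{n\gs1}a_nz^n$ satisfies no nontrivial linear differential equation with polynomial coefficients; in particular, this series is transcendental. The same is shown for Gauss words, and for rooted reduced or prime alternating knot diagrams. The proof rests on a new arithmetic criterion and on congruences. For instance, there are integers $b_1,b_2,\ldots$ such that every odd prime $p$ satisfies
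$$a_{mp}\equiv b_m\pmod p\quad(0<m<p-1),$$
whereas
$$a_{(p-1)p}\equiv b_{p-1}+2\pmod p.$$
\end{abstract}

\maketitle

\section{Introduction}

In 1963 W.\,T. Tutte \cite{T} showed that the number of rooted planar maps with $n$ edges, or equivalently of rooted $4$-regular planar maps with $n$ vertices, is
$$\frac{2\cdot3^n}{(n+1)(n+2)}\binom{2n}n.$$
The latter maps are the connected projections of links, and their generating function is algebraic. In 1998 C. Sundberg and M. Thistlethwaite \cite{ST} found that the generating function of prime alternating tangles is algebraic as well. These enumerations leave the number of components free. The problem of counting the projections of \emph{knots}, that is, single closed curves, has remained without a formula.

By a \emph{curve} we mean an immersion $\gamma$ of the oriented circle into the oriented sphere whose only multiple points are $n\gs1$ transversal double points, called \emph{crossings}. Curves are considered up to orientation-preserving homeomorphisms of the circle and the sphere. A curve has $2n$ edges and $n+2$ faces, and it is \emph{rooted} if one edge is distinguished. Let $a_n$ be the number of rooted curves with $n$ crossings. Sending a point of the root edge to infinity, we see that $a_n$ also counts the \emph{long plane curves} with $n$ crossings. The sequence begins with
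$$2,\ 8,\ 42,\ 260,\ 1796,\ 13396,\ 105706,\ 870772,\ \ldots.$$

The study of such curves goes back to C.\,F. Gauss. The \emph{Gauss word} of a rooted curve lists its crossings in the order in which they are met, starting from the root; it is considered up to renaming the letters. Two crossings $a,b$ are \emph{interlaced} if they occur as $\cdots a\cdots b\cdots a\cdots b\cdots$. We call the connected components of the interlacement graph \emph{blocks}, and we call a block \emph{trivial} if it has just one crossing. Let $s(\gamma)$ and $t(\gamma)$ be the numbers of nontrivial and trivial blocks of $\gamma$; they do not depend on the root. The curve is \emph{reduced} if $t(\gamma)=0$, and \emph{prime} if moreover $s(\gamma)=1$. Every curve underlies exactly one alternating knot diagram, up to changing all crossings at once, so these curves correspond to the reduced and the prime alternating knot diagrams.

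In 1994 V.\,I. Arnold \cite{A} tabulated curves with few crossings. In 1998 S.\,M. Gusein-Zade and F.\,S. Duzhin \cite{GD} computed $a_n$ for $n\ls10$, and in 2002 J.\,L. Jacobsen and P. Zinn-Justin \cite{JZ} reached $n=22$. (For further tables and for random curves, see \cite{CZ} and \cite{Cha}.) In 2004 G. Schaeffer and P. Zinn-Justin \cite{SZ} conjectured, on physical grounds, that
\begin{equation}\label{conj}
a_n\sim c\,\mu^n\,n^{-(13+\sqrt{13})/6}
\end{equation}
for some positive constants $c$ and $\mu$.

A sequence is \emph{P-recursive} if it satisfies a nontrivial linear recurrence with polynomial coefficients. Equivalently, its generating function is \emph{D-finite}: it satisfies a nontrivial linear differential equation with polynomial coefficients. All algebraic series are D-finite. (For these facts, see \cite[Chapter 6]{St}.) As the exponent in \eqref{conj} is irrational, the conjecture predicts that $(a_n)$ is not P-recursive (cf. \cite{BRS}). To our knowledge, even the transcendence of $\sum a_nz^n$ has been open. We confirm this prediction unconditionally in Theorem \ref{main}, using congruences instead of asymptotics.

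Our first theorem is a general criterion. Let $\theta=z\,\frac{d}{dz}$. For a prime $p$ and $j\in\Z$, the \emph{Cartier operator} $\Lambda_j$ acts on Laurent series by
$$\Lambda_j\Big(\sum_nf_nz^n\Big)=\sum_mf_{mp+j}z^m.$$
Throughout the paper $R=\Z[1/M]$ for some positive integer $M$, and $\N=\{0,1,2,\ldots\}$.

\begin{theorem}\label{crit}
Let $A,B\in R[[z]]$.

{\rm (i)} Suppose that for every $N\in\N$ we have
$$\Lambda_0A\equiv B\pmod{p,\,z^N}$$
for all sufficiently large primes $p$. If $A$ is D-finite, then so is $B$.

{\rm (ii)} Let $H\in R((z))$ be nonconstant. Suppose that for every $N\in\N$ we have
\begin{equation}\label{defect}
\Lambda_0B\equiv B-z^p\,\theta H\pmod{p,\,z^{p+N}}
\end{equation}
for all sufficiently large primes $p$. Then $B$ is not D-finite.
\end{theorem}

\begin{remark}
S. Garrabrant and I. Pak \cite{GP} gave a different arithmetic obstruction to P-recursiveness, in terms of the parities of the terms. The congruences $\Lambda_0B\equiv B\pmod p$, with no correction term, were studied for algebraic series by \'E. Delaygue and T. Rivoal \cite{DR}.
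\end{remark}

The faces of a curve can be given integer \emph{indices}, uniquely up to an additive constant, so that the index on the left of each edge exceeds the index on its right by one. For $m,k\gs1$, let $W(m,k)$ be the number of rooted curves with $m$ crossings and two marked faces $f_0,f_1$ such that $\ind f_1-\ind f_0=k$. Put $b_m=\sum_{k\gs1}W(m,k)$.

\begin{theorem}\label{cong}
{\rm (i)} For any odd prime $p$ and any $m\gs1$, we have
$$a_{mp}\equiv b_{mp}\equiv b_m-\sum_{p\mid k}W(m,k)\pmod p.$$
The last sum vanishes if $m<p-1$.

{\rm (ii)} There are integers $h_{-1}=2,h_0,h_1,\ldots$ such that
$$a_{(p+j)p}\equiv b_{p+j}-jh_j\pmod p$$
for any $j\gs-1$ and any odd prime $p\gs2j+4$.
\end{theorem}

\begin{remark}
A direct count gives $b_1=6$, $b_2=44$, $b_3=366$ and $b_4=3316$. The table in \cite{JZ} agrees with Theorem \ref{cong}. For example,
\begin{align*}
a_{15}&=4434492302426\equiv b_3\pmod5,\\
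a_{20}&=401652846850965808\equiv b_4+2\pmod5.
\end{align*}
\end{remark}

Here is our principal result.

\begin{theorem}\label{main}
None of the following sequences is P-recursive:

{\rm (i)} the number $a_n$ of long plane curves with $n$ crossings;

{\rm (ii)} the number of distinct Gauss words of rooted curves with $n$ crossings;

{\rm (iii)} the number of rooted reduced curves with $n$ crossings;

{\rm (iv)} the number of rooted prime curves with $n$ crossings.

\noindent In particular, the four generating functions are transcendental.
\end{theorem}

\begin{remark}
The medial map of a planar map is a single curve if and only if the map has an odd number of spanning trees (H. Shank \cite{Sh}). Hence the number of rooted planar maps with $n$ edges and an odd number of spanning trees is not P-recursive. We make no claim about \eqref{conj} itself, nor about the numbers of unrooted curves or of knot types.
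\end{remark}

Parts (i)--(iii) belong to a family for which we have a complete answer. With the convention $0^0=1$, set
$$a_n(x,y)=\sum_\gamma x^{s(\gamma)}y^{t(\gamma)},$$
where $\gamma$ runs over the rooted curves with $n$ crossings.

\begin{theorem}\label{family}
Let $x,y\in\Q$. Then $(a_n(x,y))_{n\gs1}$ is P-recursive if and only if $x=0$.
\end{theorem}

Section 2 contains the proof of Theorem \ref{crit}. Section 3 collects three lemmas on curves in an annulus, from which Theorem \ref{cong} is deduced in Section 4. Section 5 is devoted to Theorems \ref{main} and \ref{family}.

\section{Proof of Theorem \ref{crit}}

A D-finite series with rational coefficients is annihilated by an operator
\begin{equation}\label{L}
L=\sum_{i=0}^r\ell_i(z)\theta^i\quad\text{with } r\gs1,\ \ell_i\in\Z[z],\ \ell_r\ne0.
\end{equation}
We write $\delta=\max_i\deg\ell_i$. The following lemma is in the spirit of the weak Frobenius structure of G. Christol \cite{Chr}. What matters here is that the degree bound is independent of $p$, and that one relation serves for all $p$-integral solutions.

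\begin{lemma}\label{sections}
Let $L$ be as in \eqref{L}, and put $D=r(r+1)\delta+2$. Let $p$ be a prime, and let $(i_0,j_0),\ldots,(i_r,j_r)$ be pairs of integers with $0\ls i_\nu\ls r$ and $|j_\nu|<p$. Then there are $c_0,\ldots,c_r\in\F_p[z]$, not all zero and of degree at most $D$, such that
$$\sum_{\nu=0}^rc_\nu\,\theta^{i_\nu}\Lambda_{j_\nu}F\equiv0\pmod p$$
for every $F\in\Z_{(p)}((z))$ with $LF=0$.
\end{lemma}

\begin{proof}
Put $K=(r+1)p$ and
$$\Phi_\nu(X)=\big(1-(X-j_\nu)^{p-1}\big)\binom{X-j_\nu}p^{i_\nu}\in\Q[X].$$
This polynomial is integer-valued and has degree less than $K$. If $n\not\equiv j_\nu\pmod p$, then $p\mid\Phi_\nu(n)$. If $n=mp+j_\nu$ with $m\in\Z$, then $\Phi_\nu(n)\equiv m^{i_\nu}\pmod p$, because
$$\binom{mp}p=m\binom{mp-1}{p-1}\equiv m\pmod p.$$
Hence, for every $F\in\Z_{(p)}((z))$,
\begin{equation}\label{Phi}
\Phi_\nu(\theta)F\equiv z^{j_\nu}\,(\theta^{i_\nu}\Lambda_{j_\nu}F)(z^p)\pmod p.
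\end{equation}

Write $\ell=\ell_r$, and let $LF=0$. We have $\ell\,\theta^rF=-\sum_{i<r}\ell_i\theta^iF$ and
$$\ell^{n+1}\theta^{n+1}F=\ell\,\theta(\ell^n\theta^nF)-n(\theta\ell)\,\ell^n\theta^nF.$$
By induction, $\ell^n\theta^nF$ is a linear combination of $F,\ldots,\theta^{r-1}F$ whose coefficients lie in $\Q[z]$, have degree at most $n\delta$, and do not depend on $F$. Thus
$$\ell^K\Phi_\nu(\theta)F=\sum_{i=0}^{r-1}Q_{\nu,i}\,\theta^iF$$
with $Q_{\nu,i}\in\Q[z]$ of degree at most $K\delta$, independent of $F$.

Now seek $P_0,\ldots,P_r\in\Q[z]$ of degree at most $rK\delta$ with
$$\sum_{\nu=0}^rP_\nu Q_{\nu,i}=0\quad\text{for }i=0,\ldots,r-1.$$
This is a homogeneous linear system with $(r+1)(rK\delta+1)$ unknowns and $r((r+1)K\delta+1)$ equations, so it has a nonzero solution. After scaling, all $P_\nu$ lie in $\Z[z]$ and not all of them vanish modulo $p$. As $\ell\ne0$, we have $\sum_\nu P_\nu\Phi_\nu(\theta)F=0$ in $\Q((z))$. By \eqref{Phi},
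\begin{equation}\label{rel}
\sum_{\nu=0}^rz^{p+j_\nu}P_\nu(z)\,(\theta^{i_\nu}\Lambda_{j_\nu}F)(z^p)\equiv0\pmod p.
\end{equation}
The polynomials $z^{p+j_\nu}P_\nu$ have degree at most $2p+rK\delta=Dp$. Choose $e\in\{0,\ldots,p-1\}$ for which the polynomials $c_\nu=\Lambda_e(z^{p+j_\nu}P_\nu)\bmod p$ are not all zero. Since $\Lambda_e(P(z)Y(z^p))=(\Lambda_eP)\,Y$, applying $\Lambda_e$ to \eqref{rel} gives the required relation.
\end{proof}

\begin{lemma}\label{indep}
Let $B\in R[[z]]$ and $r\gs1$, and assume that $B,\theta B,\ldots,\theta^{r-1}B$ are linearly independent over $\Q(z)$. For any $D\in\N$ there is $N\in\N$ with the following property for all sufficiently large primes $p$. If $c_0,\ldots,c_{r-1}\in\F_p[z]$ have degree at most $D$ and
$$\sum_{i=0}^{r-1}c_i\,\theta^iB\equiv0\pmod{p,\,z^N},$$
then $c_0=\cdots=c_{r-1}=0$.
\end{lemma}

\begin{proof}
The series $z^e\theta^iB$ with $0\ls e\ls D$ and $0\ls i<r$ are linearly independent over $\Q$. So, for some $N$, the matrix of their first $N$ coefficients has a nonzero minor of order $r(D+1)$. This minor remains nonzero modulo every large prime.
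\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
(i) Let $LA=0$ with $L$ as in \eqref{L}. For each $p\nmid M$, Lemma \ref{sections} with the pairs $(0,0),\ldots,(r,0)$ gives a nontrivial relation $\sum_{i=0}^rc_i\theta^i\Lambda_0A\equiv0\pmod p$ with $\deg c_i\ls D$. Hence, for every $N$ and all large $p$,
$$\sum_{i=0}^rc_i\,\theta^iB\equiv0\pmod{p,\,z^N}.$$
By Lemma \ref{indep}, the series $B,\ldots,\theta^rB$ are linearly dependent over $\Q(z)$.

(ii) Put $G=\theta H\ne0$, and let $v\in\Z$ be the order of $G$ at $z=0$. By \eqref{defect}, we have $B\ne0$ and
\begin{equation}\label{near}
\Lambda_0B\equiv B\pmod{p,\,z^{p+v}}
\end{equation}
for all large $p$. Suppose that $B$ is D-finite, and choose $L$ as in \eqref{L} with $LB=0$ and $r$ minimal. Then Lemma \ref{indep} applies to $B$ and $r$. Below, $p$ is a sufficiently large prime.

We first show that $LG=0$. Lemma \ref{sections} gives $c_0,\ldots,c_r\in\F_p[z]$, not all zero and of degree at most $D$, with
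\begin{equation}\label{Lp}
\sum_{i=0}^rc_i\,\theta^i\Lambda_0B\equiv0\pmod p.
\end{equation}
Together with \eqref{near} and $LB=0$, this yields
$$\sum_{i=0}^{r-1}(\ell_rc_i-c_r\ell_i)\,\theta^iB\equiv0\pmod{p,\,z^{p+v}}.$$
The coefficients have degree at most $D+\delta$, so Lemma \ref{indep} shows that $\ell_rc_i=c_r\ell_i$ in $\F_p[z]$ for all $i$. Since $\ell_r\not\equiv0\pmod p$, we must have $c_r\ne0$. Multiplying \eqref{Lp} by $\ell_r$ and cancelling $c_r$, we get $L\Lambda_0B\equiv0\pmod p$. Now apply $L$ to \eqref{defect}. Modulo $p$ the operator $L$ commutes with multiplication by $z^p$, and it does not lower the order of a series. Hence, for every $N$, we have $LG\equiv0\pmod{p,\,z^N}$ for all large $p$. As $LG$ does not depend on $p$, it is zero.

Next we apply Lemma \ref{sections} to the pairs $(0,0),\ldots,(r-1,0),(0,v)$. It gives $d_0,\ldots,d_r\in\F_p[z]$, not all zero and of degree at most $D$, such that
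\begin{equation}\label{both}
\sum_{i=0}^{r-1}d_i\,\theta^i\Lambda_0F+d_r\,\Lambda_vF\equiv0\pmod p
\end{equation}
holds both for $F=G$ and for $F=B$. We have $\Lambda_0G=p\,\theta\Lambda_0H\equiv0\pmod p$. On the other hand $\Lambda_vG\not\equiv0\pmod p$, since its constant term is the lowest coefficient of $G$. So \eqref{both} with $F=G$ forces $d_r=0$. Then \eqref{both} with $F=B$, combined with \eqref{near}, gives
$$\sum_{i=0}^{r-1}d_i\,\theta^iB\equiv0\pmod{p,\,z^{p+v}}.$$
By Lemma \ref{indep} all the $d_i$ vanish, which is a contradiction.
\end{proof}

\section{Some lemmas}

An \emph{annular curve} is a curve $\gamma$ with two marked faces $f_0,f_1$ such that $k=\ind f_1-\ind f_0$ is positive. We normalize the indices by $\ind f_0=0$, and we choose a point, called a \emph{pole}, in each marked face. The complement of the poles is an annulus. We measure winding numbers in it with the sign for which $\gamma$ has winding number $k$.

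Let $\gamma$ have $m$ crossings, and let $d\gs3$. Under the $d$-fold cyclic covering of the sphere branched at the poles, the preimage of $\gamma$ consists of $\gcd(d,k)$ closed curves. If $\gcd(d,k)=1$, it is therefore a single annular curve $\gamma^{(d)}$ with $dm$ crossings. It runs $d$ times over $\gamma$, and the covering multiplies winding numbers by $d$, so $\gamma^{(d)}$ again has winding number $k$. The deck transformations shift its edges by the multiples of $2m$ along the curve. Thus a root of $\gamma$ makes $\gamma^{(d)}$ a well-defined rooted annular curve.

The first lemma is an instance of the method of quotient maps of V.\,A. Liskovets (see \cite{Li}).

\begin{lemma}\label{fixed}
Let $p$ be an odd prime and $m\gs1$. Let $\mathcal E$ be the set of rooted annular curves with $m$ crossings whose winding number is not divisible by $p$. For rooted curves and rooted annular curves with $mp$ crossings, let $\tau$ move the root forward by $2m$ edges.

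{\rm (i)} Forming $\gamma^{(p)}$ and forgetting the marked faces is a bijection from $\mathcal E$ onto the set of rooted curves with $mp$ crossings fixed by $\tau$.

{\rm (ii)} The map $\gamma\mapsto\gamma^{(p)}$ is a bijection from $\mathcal E$ onto the set of rooted annular curves with $mp$ crossings fixed by $\tau$.
\end{lemma}

\begin{proof}
The deck transformations show that $\gamma^{(p)}$ is fixed by $\tau$.

(i) Let $\tilde\gamma$ be a rooted curve fixed by $\tau$. Its map has an orientation-preserving automorphism $\sigma$ which shifts every edge by $2m$ along the curve. Such an automorphism is determined by the image of one directed edge, so $\sigma$ is unique and has order $p$. Realize $\sigma$ as a homeomorphism of order $p$ by means of the barycentric subdivision. By the Riemann--Hurwitz formula, it has exactly two fixed points and the quotient is a sphere.

No edge is fixed by $\sigma$. No crossing is fixed either, since otherwise $\sigma^2\ne1$ would fix the two edges leaving it. So the fixed points are the centres of two distinct faces. The quotient of $\tilde\gamma$ is thus a rooted curve with $m$ crossings and two distinguished faces. Its preimage is a single curve, so the difference of their indices is prime to $p$. In particular, exactly one ordering of these faces makes the difference positive. We obtain an element of $\mathcal E$, and this construction is inverse to lifting.

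(ii) If $\tilde\gamma$ is annular and fixed by $\tau$, then $\sigma$ preserves both marked faces. They are therefore the two faces containing the fixed points, and their order is determined by the positivity of the winding number. So (ii) follows from (i).
\end{proof}

An \emph{arc} of a curve $\gamma$ is a proper closed interval $I$ of the parameter circle. It is \emph{saturated} if $\gamma^{-1}(\gamma(I))=I$. In this case no crossing in $\gamma(I)$ is interlaced with a crossing outside $\gamma(I)$, so the crossings in $\gamma(I)$ form a union of blocks.

Let $\gamma$ be annular. An arc $I$ is \emph{local} if it is saturated and every closed path in $\gamma(I)$ has winding number zero. A block is \emph{local} if it lies in $\gamma(I)$ for some local arc $I$. Let $s_0(\gamma)$ and $t_0(\gamma)$ be the numbers of nontrivial and trivial local blocks. Put $\ve(\gamma)=0$ if all blocks are local, and $\ve(\gamma)=1$ otherwise.

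\begin{lemma}\label{blocks}
Let $\gamma$ be an annular curve, and let $d\gs3$ be prime to its winding number. Then
\begin{equation}\label{st}
s(\gamma^{(d)})=d\,s_0(\gamma)+\ve(\gamma),\qquad t(\gamma^{(d)})=d\,t_0(\gamma),
\end{equation}
and
\begin{equation}\label{st0}
s_0(\gamma^{(d)})=d\,s_0(\gamma),\qquad t_0(\gamma^{(d)})=d\,t_0(\gamma),\qquad\ve(\gamma^{(d)})=\ve(\gamma).
\end{equation}
\end{lemma}

\begin{proof}
Write $\tilde\gamma=\gamma^{(d)}$. If $I$ is a local arc of $\gamma$, then the covering is trivial over $\gamma(I)$. So $I$ lifts to $d$ disjoint saturated arcs of $\tilde\gamma$, each with the same word as $I$. Hence the crossings above a local block form $d$ blocks of the same size as that block.

Identify the parameter circle of $\tilde\gamma$ with the unit circle so that the deck group acts by rotations, and draw each crossing as the chord joining its two parameters. The chords of a block form a connected set which meets no other chord. Consequently any other block lies between two consecutive parameters of the given block, and distinct blocks have disjoint convex hulls. In particular, at most one hull contains the centre.

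We claim that a block $K$ whose hull avoids the centre lies above a local block. Let $J$ be the shortest arc containing the parameters of $K$. It is saturated and shorter than a half circle. Suppose that $J$ meets $gJ$ for a deck transformation $g\ne1$. These arcs have equal length, so the segment joining the ends of $J$ meets the segment joining the ends of $gJ$. Then $gK=K$. But a convex set invariant under a nontrivial rotation contains the centre, a contradiction.

Thus the $d$ translates of $J$ are disjoint. They are saturated, so their images under $\tilde\gamma$ are disjoint too. It follows that $J$ projects to a saturated arc $I$ of $\gamma$, and that the covering maps $\tilde\gamma(J)$ homeomorphically onto $\gamma(I)$. Every closed path in $\gamma(I)$ then lifts to a closed path, so its winding number is divisible by $d$. A simple closed path has winding number $0$ or $\pm1$, hence here $0$. The simple closed paths generate the first homology group of the graph $\gamma(I)$, so $I$ is local. This proves the claim.

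By the claim, if $\ve(\gamma)=1$ then the crossings above the nonlocal blocks form a single block. It has at least $d$ crossings, so it is nontrivial. This gives \eqref{st}.

Finally, $\tilde\gamma^{(d)}=\gamma^{(d^2)}$. Applying \eqref{st} to both sides, we get
$$d\,s_0(\tilde\gamma)+\ve(\tilde\gamma)=d^2s_0(\gamma)+\ve(\gamma)\quad\text{and}\quad d\,t_0(\tilde\gamma)=d^2t_0(\gamma).$$
Since $\ve$ takes only the values $0$ and $1$, \eqref{st0} follows.
\end{proof}

\begin{lemma}\label{poly}
Let $w:\N\times\N\times\{0,1\}\to R$ be any function, and put
$$W_w(m,k)=\sum_\gamma w\big(s_0(\gamma),t_0(\gamma),\ve(\gamma)\big),$$
where $\gamma$ runs over the rooted annular curves with $m$ crossings and winding number $k$.

{\rm (i)} If $k>m+1$, then $W_w(m,k)=0$.

{\rm (ii)} For each $j\gs-1$ there is a polynomial $u_j(X)$ such that
$$W_w(k+j,k)=2(k+j)\,u_j(k)\quad\text{for all }k\gs2j+4.$$
It is an $R$-linear combination of polynomials $\binom{X+e}i$ with $e\in\Z$ and $0\ls i\ls j+1$. Moreover, $u_{-1}(X)=w(0,0,1)$.
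\end{lemma}

\begin{proof}
(i) Let $\gamma$ be an annular curve with $m$ crossings and winding number $k$. \emph{Label} each edge with the mean of the indices of its two faces. The four corners at a crossing have indices $i-1,i,i+1,i$ for some $i$, which we call the \emph{level} of the crossing. One of the two passages through it changes the label from $i-\frac12$ to $i+\frac12$, and the other changes it from $i+\frac12$ to $i-\frac12$.

A path from $f_0$ to $f_1$ crosses edges with all the labels $\frac12,\frac32,\ldots,k-\frac12$. As $\gamma$ is a single closed curve, each of the levels $1,\ldots,k-1$ contains a crossing. Call one of these $k-1$ levels \emph{thin} if it contains exactly one crossing, and \emph{thick} otherwise. If there are $\nu$ thick levels, then
\begin{equation}\label{thick}
m\gs k-1+\nu.
\end{equation}
This proves (i).

(ii) We work first with unrooted annular curves. Let $c$ be the crossing of a thin level $i$. It divides $\gamma$ into a loop $\gamma_-$ with all labels less than $i$ and a loop $\gamma_+$ with all labels greater than $i$. These loops have no other common point. Smooth $c$ according to the orientation. Then $\gamma_-$ and $\gamma_+$ become disjoint closed curves, possibly simple, bordering a common annular region $\Omega$ of index $i$. The other regions bordered by $\gamma_-$ have index at most $i$, and those bordered by $\gamma_+$ have index at least $i$. So $\Omega$ separates $f_0$ from $f_1$, and $\gamma_-$ and $\gamma_+$ have the nonzero winding numbers $i$ and $k-i$.

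For $l\gs1$ we \emph{stretch $c$ to length $l$} as follows. The smoothing leaves a short segment across $\Omega$ in the place of $c$. Draw in $\Omega$ disjoint simple closed curves of winding number $1$, $l-1$ in number, each meeting this segment once. Then undo a smoothing along each of the $l$ pieces of the segment. The result is a single annular curve. In its Gauss word the two occurrences of $c$ are replaced by $c_1\cdots c_l$ and $c_l\cdots c_1$. Both $m$ and $k$ increase by $l-1$, the level $i$ is replaced by $l$ consecutive thin levels, and the higher levels are shifted. The new curve is determined by $l$ and the two loops $\gamma_\pm$ with their marked faces and base points.

Conversely, suppose that the levels $i,\ldots,i+l-1$ are thin. For $i\ls h<i+l-1$, exactly two edges have the label $h+\frac12$, and they join the crossings of the levels $h$ and $h+1$ in opposite directions. After smoothing the $l$ crossings, these pairs of edges become $l-1$ disjoint simple closed curves of winding number $1$, lying between the lowest and the highest loop. Hence this run of thin levels arises by stretching from a unique annular curve.

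Stretching preserves $s_0$, $t_0$ and $\ve$. Indeed, a saturated arc passing through the crossing of a thin level contains one of its two loops, and so it is not local. Thus $\ve=1$ before and after stretching. Moreover, every local arc which passes through a crossing lies within $\gamma_-$ or $\gamma_+$, and stretching alters neither these loops nor the poles.

Call an annular curve a \emph{skeleton} if it has a thin level but no two consecutive thin levels. By the above, an annular curve with a thin level corresponds bijectively to a skeleton $\eta$ together with a length $l\gs1$ for each thin level of $\eta$.

Fix $j\gs-1$, and consider the annular curves with $m-k=j$; this condition is invariant under stretching. By \eqref{thick} they have at most $j+1$ thick levels. If $\eta$ is a skeleton among them, with $\rho(\eta)$ thin levels and winding number $k(\eta)$, then
$$1\ls\rho(\eta)\ls j+2\quad\text{and}\quad k(\eta)\ls2j+4.$$
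So there are only finitely many such skeletons.

Now let $k\gs2j+4$. Then $k-1>j+1$, so every annular curve with $k+j$ crossings and winding number $k$ has a thin level $i$. An automorphism of this annular curve fixes the edge with label $i+\frac12$ leaving the crossing of that level, and is therefore trivial. Hence the curve has exactly $2(k+j)$ distinct rootings. The lengths attached to a skeleton $\eta$ are $\rho(\eta)$ positive integers with sum $k-k(\eta)+\rho(\eta)$. So the desired formula holds with
$$u_j(X)=\sum_\eta w\big(s_0(\eta),t_0(\eta),1\big)\binom{X-k(\eta)+\rho(\eta)-1}{\rho(\eta)-1}.$$
For $j=-1$ the only skeleton is the figure eight with its two lobes marked. It has $\rho=1$ and $s_0=t_0=0$, whence $u_{-1}(X)=w(0,0,1)$.
\end{proof}

\section{Proof of Theorem \ref{cong}}

We prove a weighted version, which will also be used in Section 5. Call a function $\omega:\N\times\N\to R$ \emph{admissible} if there are $x,y\in R$ such that
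\begin{equation}\label{adm}
\omega(ps+\ve,\,pt)\equiv\omega(\ve,0)\,x^sy^t\pmod p
\end{equation}
for all $s,t\in\N$, $\ve\in\{0,1\}$ and odd primes $p\nmid M$. Given such $\omega,x,y$, put $w(s,t,\ve)=\omega(\ve,0)x^sy^t$ and
$$a_n^\omega=\sum_\gamma\omega\big(s(\gamma),t(\gamma)\big),\qquad b_n^\omega=\sum_{k\gs1}W_w(n,k),$$
where $\gamma$ runs over the rooted curves with $n$ crossings.

\begin{theorem}\label{aux}
Let $\omega$ be admissible. There are $h_{-1}=2\omega(1,0),h_0,h_1,\ldots\in R$ such that the following holds for every odd prime $p\nmid M$. For all $m\gs1$ we have
\begin{equation}\label{c1}
a^\omega_{mp}\equiv b^\omega_{mp}\equiv b^\omega_m-\sum_{p\mid k}W_w(m,k)\pmod p.
\end{equation}
The last sum vanishes for $m<p-1$, and
\begin{equation}\label{c2}
\sum_{p\mid k}W_w(p+j,k)\equiv jh_j\pmod p\quad\text{for }-1\ls j\ls\frac{p-4}2.
\end{equation}
\end{theorem}

\begin{proof}
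Let $\mathcal E$ and $\tau$ be as in Lemma \ref{fixed}, and abbreviate $w(s_0(\gamma),t_0(\gamma),\ve(\gamma))$ to $w(\gamma)$. The weights do not depend on the root, and $\tau^p$ is the identity. So, modulo $p$, only the fixed points of $\tau$ contribute to $a^\omega_{mp}$ and $b^\omega_{mp}$. (For this use of the rotation of the root in the case of meanders, cf. \cite{LZ}.)

By Lemma \ref{fixed}(i), \eqref{st} and \eqref{adm},
$$a^\omega_{mp}\equiv\sum_{\gamma\in\mathcal E}\omega\big(ps_0(\gamma)+\ve(\gamma),\,pt_0(\gamma)\big)\equiv\sum_{\gamma\in\mathcal E}w(\gamma)\pmod p.$$
By Lemma \ref{fixed}(ii), \eqref{st0} and Fermat's little theorem,
$$b^\omega_{mp}\equiv\sum_{\gamma\in\mathcal E}\omega(\ve(\gamma),0)\,x^{ps_0(\gamma)}y^{pt_0(\gamma)}\equiv\sum_{\gamma\in\mathcal E}w(\gamma)\pmod p.$$
Since $\sum_{\gamma\in\mathcal E}w(\gamma)=\sum_{p\nmid k}W_w(m,k)$, we obtain \eqref{c1}. The vanishing for $m<p-1$ follows from Lemma \ref{poly}(i).

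Let $u_j$ be as in Lemma \ref{poly}(ii), and put $h_j=2u_j(0)$. Then $h_j\in R$, because $\binom ei\in\Z$ for $e\in\Z$. Also $h_{-1}=2w(0,0,1)=2\omega(1,0)$. Suppose that $j\gs-1$ and $p\gs2j+4$. Then $p+j+1<2p$, so only $k=p$ contributes to the sum in \eqref{c2}. As $p>j+1$, the coefficients of $u_j$ are $p$-integral. Therefore
$$W_w(p+j,p)=2(p+j)u_j(p)\equiv2j\,u_j(0)=jh_j\pmod p,$$
which is \eqref{c2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cong}]
Take $R=\Z$, $\omega=1$ and $x=y=1$ in Theorem \ref{aux}. Then $a_n^\omega=a_n$, $W_w=W$ and $b_n^\omega=b_n$. Part (i) is \eqref{c1}, and part (ii) follows from \eqref{c1} and \eqref{c2}.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{family}}

\begin{lemma}\label{notP}
If $\omega$ is admissible and $\omega(1,0)\ne0$, then $(a_n^\omega)_{n\gs1}$ is not P-recursive.
\end{lemma}

\begin{proof}
With $h_j$ as in Theorem \ref{aux}, set
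$$A=\sum_{n\gs1}a_n^\omega z^n,\qquad B=\sum_{n\gs1}b_n^\omega z^n,\qquad H=\sum_{j\gs-1}h_jz^j.$$
The series $H$ is nonconstant, since $h_{-1}=2\omega(1,0)\ne0$. For any $N\in\N$ and any prime $p\gs2N+3$ not dividing $M$, Theorem \ref{aux} gives
$$\Lambda_0A\equiv\Lambda_0B\equiv B-z^p\,\theta H\pmod{p,\,z^{p+N}}.$$
By Theorem \ref{crit}(ii), $B$ is not D-finite. The same congruence shows that $\Lambda_0A\equiv B\pmod{p,\,z^{p-1}}$. So $A$ is not D-finite either, by Theorem \ref{crit}(i).
\end{proof}

The next lemma is classical (cf. \cite{DT} and \cite{CW}). We include a proof, in which the parity count follows the approach in \cite{Gh}.

\begin{lemma}\label{gauss}
The Gauss word of a rooted curve $\gamma$ is the Gauss word of exactly $2^{s(\gamma)+t(\gamma)}$ rooted curves.
\end{lemma}

\begin{proof}
Give each crossing a sign, according as its second passage crosses the first from the right or from the left. The word and the signs determine the cyclic order of the edges at each crossing, and hence the rooted curve. So we must count the possible sign vectors.

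Let $I$ be a saturated arc which avoids a base point on the root edge and whose ends are not crossings. The rest of the curve is connected, so there is a disc which meets the curve exactly in $\gamma(I)$ and has the two ends on its boundary. Reflecting this disc while keeping the ends fixed preserves the word and changes exactly the signs in $\gamma(I)$. For a block $K$, the subword from the first to the last letter of $K$ is saturated, and so is each gap between consecutive letters of $K$ in this subword. Reflecting the subword and then all its gaps changes exactly the signs of $K$. Thus there are at least $2^{s(\gamma)+t(\gamma)}$ sign vectors.

It remains to show that, for interlaced crossings $a$ and $b$, the word and the sign of $a$ determine the sign of $b$. Write the word cyclically as $aXbYaZbT$, and consider the loops $\alpha=aXbYa$ and $\beta=bYaZb$. Push $\beta$ slightly to the left along the common part $bYa$. The two loops then cross an even number of times.

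Away from $a$ and $b$, a letter occurring twice in $Y$ contributes two intersections, a letter occurring in two of $X,Y,Z$ contributes one, and the other letters contribute none. Near $b$ there is one intersection if $Z$ arrives from the right of $\alpha$, and none otherwise. Near $a$ there is one intersection if $X$ leaves to the left of $\beta$, and none otherwise. Hence the product of the signs of $a$ and $b$ depends only on the word.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{main} and \ref{family}]
Let $x,y\in\Q$, and let $M$ be a common denominator of $x$ and $y$. The function $\omega(s,t)=x^sy^t$ is admissible by Fermat's little theorem, and $a_n^\omega=a_n(x,y)$.

\emph{Case} 1. $x\ne0$.

Here $\omega(1,0)\ne0$, so $(a_n(x,y))$ is not P-recursive by Lemma \ref{notP}.

\emph{Case} 2. $x=0$.

Only curves without interlaced crossings contribute. There are $\binom{2n}n/(n+1)$ words with $n$ letters, each occurring twice, in which no two letters are interlaced. Each of them is realized by successively adding small loops to a circle. Hence Lemma \ref{gauss} gives
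$$a_n(0,y)=\frac{(2y)^n}{n+1}\binom{2n}n,$$
which is P-recursive. This proves Theorem \ref{family}.

The sequences in parts (i) and (iii) of Theorem \ref{main} are $a_n(1,1)$ and $a_n(1,0)$. By Lemma \ref{gauss}, the sequence in part (ii) is $a_n(\frac12,\frac12)$. So these three parts follow from Case 1.

For part (iv), take $R=\Z$, and let $\omega(s,t)$ be $1$ for $(s,t)=(1,0)$ and $0$ otherwise. Then $a_n^\omega$ counts the rooted prime curves. For $\ve\in\{0,1\}$ we have $\omega(ps+\ve,pt)=1$ exactly when $\ve=1$ and $s=t=0$. Thus \eqref{adm} holds with $x=y=0$, and Lemma \ref{notP} applies because $\omega(1,0)=1$.

Finally, the four generating functions are transcendental, since algebraic series are D-finite.
\end{proof}

\end{document}
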